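# Einstein metrics on cohomogeneity one Kähler manifolds beyond the Fano range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the projective bundles $\mathbb P(\mathcal O^{m}\oplus\mathcal L^{m'})$ over products of positive Kähler–Einstein manifolds. For a given base and fibre, only finitely many of them are Fano. We show that, when the fibre has complex dimension at least two, all but finitely many carry a Hermitian Einstein metric (with a restriction on the base when $m'=1$). For $\mathbb{CP}^1$-bundles we decide, up to finitely many cases, which ones carry an Einstein metric of cohomogeneity one type. Consequently, in each complex dimension $n\ge3$, projective manifolds with positive Hermitian Einstein metrics realize infinitely many homotopy types. Moreover $\mathbb{CP}^1\times\mathbb{CP}^m$ ($m\ge2$) and $S^2\times S^2\times S^2$ carry infinitely many Einstein metrics.

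## 1. Introduction

When a compact group acts with hypersurface orbits, the Einstein equation becomes a boundary value problem for ordinary differential equations. The first inhomogeneous compact examples with positive scalar curvature, due to Page [Pa] and Bérard-Bergery [BB], are of this kind. So are the Kähler–Einstein metrics of Sakane [Sa] and Koiso–Sakane [KS].

Podestà and Spiro [PS] classified the Kähler manifolds with an ordinary cohomogeneity one action and projectable complex structure. They proved that such a manifold is Kähler–Einstein exactly when two conditions hold: a Fano condition and the vanishing of a Futaki integral. They also observed that these conditions are very restrictive when a singular orbit has complex codimension greater than one.

Page's metric shows that the Futaki condition can be avoided by leaving the Kähler category. This was extended in [BB], [PP] and, most generally, by Wang and Wang [WW]. As far as we know, however, all these constructions keep the twisting of the bundle bounded by the Fano indices of the base. In complex dimension two this is unavoidable: a compact complex surface with a positive Hermitian Einstein metric is del Pezzo (LeBrun, see [Le]). Our purpose is to show that in higher dimensions the Fano condition can be dropped as well, and to determine what remains of it.

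Let $B=B_1\times\dots\times B_r$, where each $B_j$ is a compact Kähler–Einstein manifold with positive first Chern class. Write $c_1(B_j)=I_j\alpha_j$ with $\alpha_j$ indivisible and $I_j>0$. For $q\in\mathbb Z^r$, let $\mathcal L_q$ be the line bundle with first Chern class $\sum q_j\alpha_j$. For $m\ge m'\ge1$ put
$$M(q;m,m')=\mathbb P\big(\mathcal O^{\oplus m}\oplus \mathcal L_q^{\oplus m'}\big)\longrightarrow B .$$
If the $B_j$ are flag manifolds, this is a cohomogeneity one manifold of the type studied in [PS], with singular orbits of complex codimensions $m$ and $m'$. It can be Fano only if $|q_j|<I_j$ for all $j$.

We call a metric on $M(q;m,m')$ *adapted* if it has the form (2.1) below. The metrics in [KS] and [WW] are adapted. Adapted metrics are Hermitian, and they have cohomogeneity at most one when the $B_j$ are homogeneous.

**Theorem 1.1.** *Let $m\ge2$. If $m'=1$, assume that $r=1$ or that $\dim_{\mathbb C}B_j\ge5$ for all $j$. Then, for all but finitely many $q\in\mathbb Z^r$, the manifold $M(q;m,m')$ carries an adapted Einstein metric of positive scalar curvature.*

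For $\mathbb{CP}^1$-bundles, a part of the Fano condition survives: it has to hold on one factor of the base.

**Theorem 1.2.** *Let $m=m'=1$.*

1. *If $|q_j|\ge I_j$ for every $j$, then $M(q;1,1)$ has no adapted Einstein metric.*
2. *Apart from finitely many $q\in\mathbb Z^r$, if $|q_j|<I_j$ for at least one $j$, then $M(q;1,1)$ has an adapted Einstein metric of positive scalar curvature.*

If the $B_j$ are irreducible Hermitian symmetric spaces, Theorem 1.2 is a statement about all invariant metrics (see §2.1). For instance, up to finitely many exceptions, $\mathbb P(\mathcal O\oplus\mathcal O(q_1,q_2))\to\mathbb{CP}^1\times\mathbb{CP}^1$ has an $SU(2)^2\times U(1)$-invariant Einstein metric if and only if $\min(|q_1|,|q_2|)\le1$.

**Corollary 1.3.** *For every $n\ge3$ there are infinitely many pairwise non homotopy equivalent smooth projective toric $n$-folds with a cohomogeneity one Hermitian Einstein metric of positive scalar curvature. They can be chosen with $b_2=3$ if $n=3$, and with $b_2=2$ if $n\ge4$.*

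Thus neither LeBrun's theorem nor the boundedness of Fano manifolds [KMM] extends to positive Hermitian Einstein metrics on projective manifolds of dimension at least three.

**Corollary 1.4.** *Each of the following manifolds carries infinitely many pairwise non homothetic Einstein metrics:*

1. *$\mathbb{CP}^1\times\mathbb{CP}^m$ for $m\ge2$, and more generally $\mathbb P(E)$ for every complex vector bundle $E\to\mathbb{CP}^1$ of rank at least three;*
2. *$S^2\times S^2\times Q$ and $(\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2)\times Q$, for every closed Einstein manifold $Q$ of positive scalar curvature.*

The construction runs as follows. When the twist is large, we make the circle orbits short. After unwrapping the circle, the metric is close to the product of a Wang–Ziller Einstein circle bundle [WZ] with a suspension or a join. The latter has two conical singularities. We replace them by Ricci flat caps of Taub–NUT, Taub–bolt or Schwarzschild type, whose circle has finite length at infinity. The matching problem turns out to be unobstructed, because the spectrum of the circle bundle avoids that of a round sphere.

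**Remark 1.5.** The building blocks are known: the circle bundles come from [WZ], and the caps from [BB] and [PP]. Desingularizing a conical cohomogeneity one Einstein metric by Ricci flat caps is an idea of Böhm [Bo]. His caps are asymptotically conical, and his infinite families come from an oscillation that occurs only for cones of dimension at most nine. Capping off a short circle is in the spirit of Anderson's Dehn filling [An] and of Foscolo's ALF gluing [Fo]. Infinite series of Einstein metrics on odd dimensional sphere bundles over $S^2$ were found in [HSY] and [GLPP]. For recent cohomogeneity one examples, see [Ch] and [CR].

**Remark 1.6.** We do not determine the finite exceptional sets. We also do not treat line bundles on a flag manifold that are not of the form $\mathcal L_q$. The extra hypothesis for $m'=1$ serves only to exclude one resonance in Lemma 5.1, and we do not know whether it is needed.

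## 2. First properties of adapted metrics

### 2.1 The metrics

The manifold $M=M(q;m,m')$ contains the disjoint subbundles $Z_-=\mathbb P(\mathcal L_q^{\oplus m'})$ and $Z_+=\mathbb P(\mathcal O^{\oplus m})$, of complex codimensions $m$ and $m'$. Their complement is a $\mathbb C^*$-bundle over $B\times\mathbb{CP}^{m-1}\times\mathbb{CP}^{m'-1}$.

From now on, $j$ runs over all positive dimensional factors of this product. Let $d_j\ge2$ be the real dimension of the $j$-th factor. Normalize its Kähler–Einstein metric $g_j$ by $\operatorname{Ric}(g_j)=p_jg_j$, where $p_j$ is twice the Fano index. The Kähler form $\omega_j$ then represents $\pi\alpha_j$.

The unit circle bundle has a Chern connection form $\eta$, of period $2\pi$, with $d\eta=2\sum q_j\omega_j$. On the two projective factors, $q_j=\pm1$. An *adapted metric* is a smooth metric on $M$ which, on the complement of $Z_\pm$, has the form
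$$g=dt^2+c(t)^2\eta^2+\sum_j b_j(t)^2g_j,\qquad 0<t<T. \tag{2.1}$$
The fibre norm of the $\mathbb C^*$-bundle is identified with $\exp\int dt/c$. This makes $g$ Hermitian.

Suppose that the functions in (2.1) are analytic at $t=0$. Then $g$ extends smoothly over $Z_-$ in each of the following situations.

* **Bolt** (codimension one): $c$ is odd with $c'(0)=1$, and all $b_j$ are even and positive.
* **Nut** (codimension $m\ge2$): $c$ and the function $b$ of the factor $\mathbb{CP}^{m-1}$ are odd, with $c'(0)=b'(0)=1$. The other $b_j$ are even and positive.

These are the usual conditions for a $U(m)$-invariant metric on the normal space $\mathbb C^m$ (cf. [WW]). In both situations $\exp\int dt/c$ is an odd analytic function with nonzero derivative at $0$, so the smooth structure is the given one. The same applies at $Z_+$. In codimension one, the bolt conditions are also necessary for smoothness.

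Suppose that $m=m'=1$ and that the $B_j=G_j/K_j$ are irreducible Hermitian symmetric spaces. For the action of $\prod G_j\times U(1)$, the isotropy representation of a principal orbit is the sum of a trivial line and of the pairwise inequivalent irreducible modules $TB_j$. Hence every invariant metric is isometric to an adapted one.

### 2.2 The equations

Put $f_0=c$, $d_0=1$ and $f_j=b_j$. Let
$$L_i=f_i'/f_i,\qquad H=\sum_i d_iL_i,\qquad N=\sum_i d_i .$$
The level sets of $t$ have Ricci eigenvalues and scalar curvature
$$r_0=\sum_j\frac{d_jq_j^2c^2}{b_j^4},\qquad r_j=\frac{p_j}{b_j^2}-\frac{2q_j^2c^2}{b_j^4},\qquad S=\sum_i d_ir_i .$$
The equation $\operatorname{Ric}(g)=\Lambda g$ is equivalent (see [WW], [EW]) to
$$L_i'+HL_i=r_i-\Lambda\quad\text{for all } i, \tag{2.2}$$
$$\mathcal C:=H^2-\sum_i d_iL_i^2-S+(N-1)\Lambda=0. \tag{2.3}$$
These equations also apply when a factor with $q_j=0$ is merely an Einstein manifold. They imply
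$$H'=-\sum_i d_iL_i^2-\Lambda. \tag{2.4}$$

For arbitrary positive functions $f_i$, let $e_i$ be the left side of (2.2) minus its right side. Since $\partial S/\partial\log f_i=-2d_ir_i$, we have
$$\mathcal C'=-2H\mathcal C+2\sum_i d_i(H-L_i)e_i. \tag{2.5}$$

We shall also use the variable $s=\int_0^tc\,dt$, together with
$$\Theta=c^2,\quad W=\prod_j b_j^{d_j},\quad \ell_j=(\log b_j)_s,\quad a_j=\frac{|q_j|}{b_j^2},\quad \Psi=\frac{(\Theta W)_s}{W}=c\,(H+L_0).$$
From (2.2) and (2.4) we obtain
$$(\Theta W\ell_j)_s=W\Big(\frac{p_j}{b_j^2}-2\Theta a_j^2-\Lambda\Big),\qquad \Psi_s=-2\Lambda+\Theta\sum_jd_j(a_j^2-\ell_j^2). \tag{2.6}$$

### 2.3 Solutions near a singular orbit

The next lemma is classical.

**Lemma 2.1.** *Let $F(\sigma,w,\lambda)$ and $w^0(\lambda)$ be real analytic, with $F(0,w^0(\lambda),\lambda)=0$. Suppose that the eigenvalues of $A=D_wF(0,w^0(\lambda),\lambda)$ have nonpositive real part. Then $\sigma\,dw/d\sigma=F$ has a solution which is analytic in $(\sigma,\lambda)$ and satisfies $w(0)=w^0(\lambda)$. It is the only $C^1$ solution for small $\sigma>0$ with $w-w^0=O(\sigma)$.*

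*Proof.* For $y=w-w^0$, the equation reads $(\sigma\partial_\sigma-A)y=G(\sigma,y,\lambda)$ with $G=O(|\sigma|+|y|^2)$. Consider power series without constant term that converge absolutely on a disc. On this space $\sigma\partial_\sigma-A$ has a bounded inverse, with a bound independent of the radius. On a small disc, the contraction principle gives a solution depending analytically on $\lambda$.

For uniqueness, choose an inner product with $\langle Ay,y\rangle\le\frac14|y|^2$. The difference $y$ of two solutions satisfies $\sigma\partial_\sigma|y|^2\le|y|^2$ for small $\sigma$. So $|y|^2/\sigma$ is nonincreasing. It tends to $0$ as $\sigma\to0$, hence $y=0$. ∎

**Lemma 2.2.** *Regard $\Lambda$, and the constants $p_j,q_j^2$ of the factors which do not collapse, as arbitrary real parameters.*

1. *For any positive values $b_j(0)$, there is a solution of (2.2), (2.3) with a bolt at $t=0$.*
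2. *For any positive values $b_j(0)$ of the noncollapsing factors and any $\Delta\in\mathbb R$, there is a solution with a nut at $t=0$ and $\log(c/b)=\Delta t^2+O(t^4)$.*

*These solutions depend analytically on all the data.*

*Proof.* Let $\chi_i=1$ if $f_i$ collapses and $\chi_i=0$ otherwise. Put $n=\sum d_i\chi_i$ and $\sigma=t^2$. Write $\log f_i=\log t+\sigma w_i$ if $\chi_i=1$, and $\log f_i=\log f_i(0)+\sigma w_i$ otherwise. With $\bar\zeta=\sum d_i\zeta_i$, equation (2.2) becomes
$$\sigma\frac{dw_i}{d\sigma}=\zeta_i-w_i,\qquad 4\sigma\frac{d\zeta_i}{d\sigma}=\Big(r_i-\frac{(n-1)\chi_i}{\sigma}\Big)-\Lambda-2(n+1)\zeta_i-2\chi_i\bar\zeta-4\sigma\zeta_i\bar\zeta .$$
The term in brackets is analytic. At $\sigma=0$ it is independent of $w$, except for the two collapsing functions at a nut. There, denote the collapsing factor by $Q$ and its dimension by $d$, so that $p_Q=d+2$ and $n=d+1$. The bracket then equals $2dw_0-4dw_Q$ for $i=0$, and $(4-2d)w_Q-4w_0$ for $i=Q$.

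So at $\sigma=0$ the right side is affine, with block triangular linear part. A noncollapsing function contributes the eigenvalues $-1$ and $-(n+1)/2$. The circle at a bolt contributes $-1$ and $-3/2$. At a nut, the combinations $w_0+dw_Q$ and $w_0-w_Q$ contribute the blocks
$$\begin{pmatrix}-1&1\\-\frac d2&-\frac{2d+3}2\end{pmatrix},\qquad \begin{pmatrix}-1&1\\ \frac{d+2}2&-\frac{d+2}2\end{pmatrix}.$$
The first has negative trace and positive determinant. The second has eigenvalues $0$ and $-(d+4)/2$, and the corresponding equations have no other terms at $\sigma=0$.

Hence there is exactly one equilibrium at a bolt. At a nut there is exactly one for each value $\Delta$ of $w_0-w_Q$. Lemma 2.1 now gives the solutions of (2.2).

By (2.5), $\mathcal C\prod f_i^{2d_i}$ is constant. At a bolt $\mathcal C=O(1)$, and at a nut $\mathcal C=O(t^{-2})$ with $n\ge3$. In both cases the constant is zero. ∎

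## 3. The building blocks

### 3.1 The Ricci flat caps

Consider a single factor $Q$ with data $(d,p,q)$ and function $b$. Put $\beta_Q=\sqrt{p/(d-1)}$. The following solutions appear in [BB] and [PP]. We derive the properties that we need.

**Lemma 3.1.** *Let $\Lambda=0$. If $2|q|<p$, one of the solutions of Lemma 2.2(1) exists for all $t\ge0$, has $b'>0$ for $t>0$, and satisfies*
$$b\to\infty,\qquad c\to1,\qquad b'\to\beta_Q,\qquad bc'/c\to0\qquad(t\to\infty).$$
*If $Q=\mathbb{CP}^{m-1}$ with $m\ge2$ and $q=\pm1$, the same holds for one of the solutions of Lemma 2.2(2).*

*Proof.* Subtracting (2.4) from the equation for $L_0$ gives $b_{ss}=-q^2/b^3$. So $A=b_s^2-q^2/b^2$ is constant. The function $\mu=bb_s$ satisfies $\mu_s=A$ and $\mu^2-q^2=Ab^2$. The first equation in (2.6) becomes
$$\Psi\mu-A\Theta=p,\qquad\text{that is,}\qquad(\Theta W/\mu)_s=pW/\mu^2. \tag{3.1}$$

At a bolt, $\Psi=2$. Thus $\mu(0)=p/2>|q|$ and $A>0$.

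At a nut, write $b=te^{\varphi t^2+\cdots}$ and $c=te^{\chi t^2+\cdots}$. Then (2.4) gives $\chi=-d\varphi$. Hence $\Delta=-(d+1)\varphi$, $\mu(0)=1$ and $A=2(d+4)\varphi$. We choose $\Delta<0$, so that again $A>0$.

In both cases $\mu$ grows linearly in $s$, and $W=((\mu^2-q^2)/A)^{d/2}$. By (3.1),
$$\Theta=\frac{p\mu}{W}\int_0^s\frac{W}{\mu^2}\,ds\ \longrightarrow\ \frac{p}{(d-1)A}.$$
So the solution exists for all $t$, and $b'=c\mu/b\to\beta_Q$. Also
$$\mu\Theta_s=p+A\Theta-\frac{dA\Theta\mu^2}{\mu^2-q^2}\longrightarrow0,$$
which gives $bc'/c\to0$. Finally we rescale the metric so that $c\to1$. ∎

We call the solutions of Lemma 3.1 the *unit caps*.

### 3.2 The circle bundles

Consider a nonempty set of factors with real twists $k_j$, not all zero. Write $\gamma$ in place of $c$, and let $\Lambda>0$. The existence statement in the next lemma is due to Wang and Ziller [WZ].

**Lemma 3.2.** *There are constants $\gamma,b_j>0$ with $r_i=\Lambda$ for all $i$. Let $\mathcal A$ be the Jacobian matrix of $(-r_i)$ with respect to $(\log\gamma,\log b_j)$ at this point. Then $\mathcal A$ is diagonalizable, and its eigenvalues $\kappa$ are real and satisfy*
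$$\kappa\le2\Lambda,\qquad\kappa\ne0 .$$
*If there is only one factor, or if all $d_j\ge10$, then also $\kappa\notin(\Lambda,\frac32\Lambda]$.*

*Proof.* Put $Y_j=k_j^2\gamma^2/b_j^4$. The equations are $p_j/b_j^2=\Lambda+2Y_j$ and $\sum d_jY_j=\Lambda$. So we must solve
$$\frac{Y_j}{(\Lambda+2Y_j)^2}=\frac{k_j^2\gamma^2}{p_j^2},\qquad\sum_j d_jY_j=\Lambda .$$
The function $Y/(\Lambda+2Y)^2$ increases on $[0,\Lambda/2]$. Thus the first equations define continuous functions $Y_j(\gamma)$, starting from $0$, until one of them reaches $\Lambda/2$. At that moment $\sum d_jY_j\ge\Lambda$. The intermediate value theorem gives a solution.

Differentiating, we find $\mathcal A=2\Lambda-\mathcal B$, where
$$(\mathcal B\psi)_j=4Y_j(\psi_j-\psi_0),\qquad(\mathcal B\psi)_0=4\sum_jd_jY_j(\psi_0-\psi_j).$$
With respect to $\sum d_i\psi_i^2$, the operator $\mathcal B$ is associated with the quadratic form $4\sum d_jY_j(\psi_j-\psi_0)^2$. So it is self-adjoint and nonnegative.

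Let $\mu>4\max Y_j$ be an eigenvalue of $\mathcal B$. Then $\psi_0-\psi_j=\mu\psi_0/(\mu-4Y_j)$ and $\psi_0\ne0$. Therefore
$$1=\sum_j\frac{4d_jY_j}{\mu-4Y_j}\ge\frac{4\Lambda}{\mu}.$$
Hence the spectrum of $\mathcal B$ lies in $[0,4\max Y_j]\cup[4\Lambda,\infty)$.

If only one $Y_j$ is nonzero, then $\mathcal B$ has rank one, and its nonzero eigenvalue is $4\Lambda+4Y_j$. Otherwise $4Y_j<4\Lambda/d_j\le2\Lambda$ for all $j$. If all $d_j\ge10$, then $4Y_j\le2\Lambda/5$. All the claims follow. ∎

### 3.3 The limit solution

We treat three cases together. In each we single out one or two *sphere factors*, whose twists stay fixed. The remaining factors are called *large*.

* **Case A:** $m=m'=1$. The sphere factor $Q$ is a factor of $B$ with $2|q_Q|<p_Q$. Both ends are bolts.
* **Case B:** $m\ge2$, $m'=1$. The sphere factor is $Q=\mathbb{CP}^{m-1}$. The left end is a nut and the right end is a bolt.
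* **Case C:** $m,m'\ge2$. The sphere factors are $Q_-=\mathbb{CP}^{m-1}$ and $Q_+=\mathbb{CP}^{m'-1}$. Both ends are nuts.

In Cases A and B, we say that $Q$ is *attached* to both ends. In Case C, $Q_\pm$ is attached to $Z_\pm$. In every case, Lemma 3.1 provides a unit cap of the required type for the attached factor. For the bolt in Case B this holds because $2|q_Q|=2<2m=p_Q$.

Write the twists of the large factors as $q_j=k_j/\varepsilon$, with $\sum k_j^2=1$, and put $c=\varepsilon\gamma$. Then $(\gamma,b_j)$ must solve (2.2), (2.3) with twists $k_j$ on the large factors and $\varepsilon q_Q$ on the sphere factors. We call this system $E(\varepsilon,k)$. It makes sense also for $\varepsilon=0$.

Let $D-1$ be the total dimension of the sphere factors, and fix $\Lambda=D-1$. The system $E(0,k)$ has the following *model solution*. The functions $\gamma$ and $b_j$ ($j$ large) are the constants of Lemma 3.2. On the sphere factors,
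$$b_Q=\beta_Q\sin t\quad\text{on }(0,\pi)\qquad\text{(Cases A, B)},$$
$$b_-=\beta_{Q_-}\sin t,\quad b_+=\beta_{Q_+}\cos t\quad\text{on }(0,\pi/2)\qquad\text{(Case C)}.$$
Up to the constants $\beta$, these are the warping functions of the unit sphere $S^D$. In particular, the mean curvature $H_*$ of the model is that of the corresponding family of hypersurfaces in $S^D$.

## 4. Passing from a cap to the limit solution

Fix one end, and measure $t$ from it. Let $Q$ be the attached factor, with data $(d,p,q)$ and function $b$. Let $u=(u_i)_{i\ne Q}$ consist of $u_0=\log\gamma$ and the $\log b_j$ with $j\ne Q$. Put
$$\beta=b',\qquad v_i=bu_i',\qquad h=\sum_{i\ne Q}d_iv_i,\qquad z=\frac{c^2}{b^2}=\frac{\varepsilon^2e^{2u_0}}{b^2}.$$
After multiplication by $b^2$, the constraint (2.3) reads
$$d(d-1)\beta^2+2dh\beta+h^2-\sum_{i\ne Q}d_iv_i^2=dp-dq^2z+b^2G(u,\varepsilon,k), \tag{4.1}$$
with $G$ analytic. Suppose that $u$ is bounded, that $v,z,b$ are small, and that $\beta$ is near $\beta_Q$. Then (4.1) determines $\beta$ as an analytic function of $(u,v,z,b^2,\varepsilon,k)$. The equations (2.2) with $i\ne Q$ become
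$$b\frac{du_i}{db}=\frac{v_i}{\beta},\qquad b\frac{dv_i}{db}=-\Big(d-1+\frac h\beta\Big)v_i+\frac{b^2(r_i-\Lambda)}{\beta}. \tag{4.2}$$
Here $b^2(r_0-\Lambda)=dq^2z+O(b^2)$, and $b^2(r_i-\Lambda)=O(b^2)$ for the other $i$.

**Lemma 4.1.** *Let $\varepsilon=0$. For each $u^0$ there is a unique solution of (4.1), (4.2) with $\beta\to\beta_Q$ and $(u,v)=(u^0,0)+O(b^2)$ as $b\to0$. It solves $E(0,k)$. The functions $u$ and $b/t$ are analytic in $(t^2,u^0)$.*

*Proof.* Here $z=0$. In the variable $\sigma=b^2$, the system (4.2) has the form required in Lemma 2.1, with eigenvalues $0$ and $-(d-1)/2$. The equation $b'=\beta$ then makes $b$ an odd analytic function of $t$. The missing equation $e_Q=0$ follows from (2.5), since $H-L_Q\ne0$ near $t=0$. ∎

We call these the *conical solutions*. The model solution is one of them.

Now let $\varepsilon>0$ and put $\varrho=\varepsilon e^{u^0_0}$. The *capped solution* with parameter $u^0$ is the solution given by Lemma 2.2 with the following initial data. For $j\ne Q$ we take $b_j(0)=e^{u_j^0}$. For $b$ and $c$ we take the data of the unit cap with all lengths multiplied by $\varrho$. That is, we multiply $b(0)$ by $\varrho$ at a bolt, and $\Delta$ by $\varrho^{-2}$ at a nut.

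**Proposition 4.2.** *For $u^0$ in a bounded set there is $\delta>0$ with the following property. Let $(\varepsilon_n,k_n,u^0_n)\to(0,k,u^0)$ with $\varepsilon_n>0$. Then, for large $n$, the capped solutions exist until $b$ first reaches $\delta$. Their values $(u,v,\beta)$ at that point converge to those of the conical solution of $E(0,k)$ with parameter $u^0$.*

*Proof.* *Step 1: the cap.* Put $t=\varrho\tau$, $b=\varrho\tilde b$ and $c=\varrho\tilde c$, leaving the other $b_j$ unchanged. In the variable $\tau$ we get the system (2.2), (2.3) again. The constant $\Lambda$ is replaced by $\varrho^2\Lambda$, and for $j\ne Q$ the pair $(p_j,q_j^2)$ is replaced by $(\varrho^2p_j,\varrho^4q_j^2)$.

Since $\varrho q_j$ is bounded, all these new constants tend to zero. By Lemma 2.2 and continuous dependence, on bounded $\tau$-intervals $(\tilde b,\tilde c)$ converges in $C^1$ to the unit cap, and the other $b_j$ converge in $C^1$ to the constants $e^{u_j^0}$.

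Let $0<\theta<1$ be small. By Lemma 3.1 there is $R\ge1/\theta$ such that, for large $n$, the solution reaches $b=b_{\rm in}:=R\varrho$, and there
$$|u-u_n^0|\le\theta,\qquad|v|\le\theta,\qquad|\beta-\beta_Q|\le\theta. \tag{4.3}$$
Here we have used $u_0=(u_n^0)_0+\log\tilde c$.

*Step 2: the neck.* Choose $\theta_0>0$ such that, when $|u-u_n^0|\le1$ and $|v|,z,b\le\theta_0$, the analytic root of (4.1) satisfies $\beta\ge\beta_Q/2$ and $|h/\beta|\le1/4$. Below, $C$ denotes constants independent of $n$, $\theta$ and $\delta\le\theta_0$.

Follow the solution from $b=b_{\rm in}$ for as long as $b\le\delta$, $|u-u_n^0|\le1$ and $|v|\le\theta_0$. On this interval
$$z\le e^2\varrho^2/b^2\le e^2\theta^2(b_{\rm in}/b)^2 .$$
So for small $\theta$, the function $\beta$ remains the analytic root of (4.1). Since $d\ge2$, equation (4.2) gives
$$b\frac{d|v|}{db}\le-\frac34|v|+C\theta^2\Big(\frac{b_{\rm in}}b\Big)^2+Cb^2 .$$
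We integrate this inequality using (4.3), and then integrate the first equation of (4.2). The result is
$$|v|\le C\theta\Big(\frac{b_{\rm in}}b\Big)^{3/4}+Cb^2,\qquad|u-u_n^0|\le C\theta+Cb^2. \tag{4.4}$$
Fix $\delta$ small. For all sufficiently small $\theta$, these bounds are strictly better than the assumed ones. Hence the solution continues up to $b=\delta$, and (4.4) holds on $[b_{\rm in},\delta]$.

*Step 3: the limit.* As $n\to\infty$ we have $b_{\rm in}\to0$. By (4.2) and (4.4), every subsequence has a further subsequence that converges locally uniformly on $(0,\delta]$. The limit solves (4.1), (4.2) with $\varepsilon=0$.

Since $\theta$ is arbitrary, the limit satisfies $|v|\le Cb^2$ and $|u-u^0|\le Cb^2$. By Lemma 4.1 it is the conical solution with parameter $u^0$. Hence the whole sequence converges. ∎

## 5. Matching: proof of Theorem 1.1 and of Theorem 1.2(2)

Fix a unit vector $k^*$, and consider the model solution of $E(0,k^*)$. By (2.4), $H$ is strictly decreasing along every solution. The model crosses $H=0$ once, and so do the conical solutions with parameters near the model value.

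By Proposition 4.2 and continuous dependence, the same is true of the capped solutions when $(\varepsilon,k)$ is near $(0,k^*)$. Their Cauchy data at $H=0$ depend continuously on $u^0$. As $(\varepsilon,k)\to(0,k^*)$, these data converge to those of the conical solutions, uniformly for $u^0$ in a small closed ball.

Let $\nu$ be the number of functions $f_i$, where now $f_0=\gamma$. Each end has $\nu-1$ parameters $u^0$. We define a *matching map* $\Xi_{\varepsilon,k}$, using capped solutions for $\varepsilon>0$ and conical solutions for $\varepsilon=0$.

*In Case A* we use only the left end. We let $\Xi_{\varepsilon,k}(u^0)\in\mathbb R^{\nu-1}$ be the vector $(L_i)_{i\ne Q}$ at $H=0$. If it vanishes, then all the $L_i$ vanish there. The solution then extends by reflection to a solution with two bolts.

*In Cases B and C* we record, at $H=0$, the vector $(\log f_i)$ modulo multiples of $(1,\dots,1)$, and the vector $(L_i)$, which satisfies $\sum d_iL_i=0$. This gives a point of $\mathbb R^{2\nu-2}$. Near the model, $S$ is positive, and it is homogeneous of degree $-2$ in the $f_i$. Hence, by (2.3), this point determines the full Cauchy data smoothly.

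We let $\Xi_{\varepsilon,k}(u^0_-,u^0_+)\in\mathbb R^{2\nu-2}$ be the difference of the points obtained from the two ends. For the right end the signs of the $L_i$ are reversed. At a zero of $\Xi_{\varepsilon,k}$, the two solutions join to form one solution.

**Lemma 5.1.** *In Case B, assume the extra hypothesis of Theorem 1.1. Then in all three cases the model is a nondegenerate zero of $\Xi_{0,k^*}$.*

*Proof.* Take a vector in the kernel of the differential. In Cases B and C, it gives first variations of the left and right families which differ by an infinitesimal translation in $t$.

Let $\psi$ be the first variation of $(\log\gamma,\log b_j)_{j\text{ large}}$. These functions are constant on the model, so $\psi$ is not affected by translations. Thus $\psi$ is defined on the whole interval. In Case A we have $\psi'(\pi/2)=0$, and we extend $\psi$ by reflection.

For $\varepsilon=0$, the corresponding $r_i$ depend only on $\gamma$ and the large factors. Hence
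$$\psi''+H_*\psi'+\mathcal A\psi=0 .$$
By Lemma 4.1, $\psi$ is even and analytic at both ends. So each component of $\psi$ along an eigenvector of $\mathcal A$ defines a smooth function on the unit sphere $S^D$. If nonzero, this is an eigenfunction of the Laplacian, with eigenvalue $\kappa$. Therefore $\kappa=l(l+D-1)$ for some integer $l\ge0$.

Recall that $\Lambda=D-1\ge2$. We exclude each value of $l$ by Lemma 3.2.

* If $l=0$, then $\kappa=0$, which is impossible.
* If $l\ge2$, then $\kappa>2\Lambda$, which is impossible.
* If $l=1$, then $\kappa=\Lambda+1\in(\Lambda,\frac32\Lambda]$. In Case B this is excluded by our hypothesis. In Cases A and C the function is invariant under the antipodal map, so $l$ must be even.

Hence $\psi=0$. In Cases A and B, the parameter variations are the end values of $\psi$, so the proof is complete.

In Case C, it remains to consider the variations of $b_+$ at the left end and of $b_-$ at the right end. When $\gamma$ and the large factors keep their model values, the system reduces to the Einstein equations of a doubly warped product. Rescale $b_\pm$ by constants so that $p_\pm=d_\pm-1$. By (2.4), we can define $X$ and $Y$ by
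$$-\frac{b_-''}{b_-}=1+d_+X,\qquad-\frac{b_+''}{b_+}=1-d_-X,\qquad-L_-L_+=1+Y .$$
The remaining Einstein equations are
$$(d_--1)\Big(\frac{1-b_-'^2}{b_-^2}-1\Big)=-d_+(X+Y),\qquad(d_+-1)\Big(\frac{1-b_+'^2}{b_+^2}-1\Big)=d_-(X-Y). \tag{5.1}$$
Differentiate (5.1) and put $V=b_-^{d_-}b_+^{d_+}$. We get
$$(VX)'=-V(L_--L_+)Y,\qquad(b_-b_+Y)'=-b_-b_+(d_-L_--d_+L_+)X .$$

The functions $X$ and $Y$ vanish on the model. So their first variations $\dot X,\dot Y$ are unaffected by translations, and they satisfy the same equations with $b_-=\sin t$ and $b_+=\cos t$. They are bounded at both ends, by Lemma 4.1. Moreover,
$$(Vb_-b_+\dot X\dot Y)'=-Vb_-b_+\big[(\cot t+\tan t)\dot Y^2+(d_-\cot t+d_+\tan t)\dot X^2\big].$$
Integrating over $(0,\pi/2)$ gives $\dot X=\dot Y=0$. Evaluating (5.1) at the two ends, we see that the two remaining parameter variations vanish. ∎

**Proof of Theorem 1.1 and of Theorem 1.2(2).** Fix one of the Cases A, B, C. In Case A, fix also the factor $Q$ and its twist. There are only finitely many such choices, and if $r=1$ there is nothing to prove in Case A.

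Suppose that infinitely many integer twists of the large factors admit no adapted Einstein metric of positive scalar curvature. Then there is a sequence of such twists with $\varepsilon_n\to0$ and $k_n\to k^*$.

By Lemma 5.1, $\Xi_{0,k^*}$ has Brouwer degree $\pm1$ on a small closed ball around the model parameters. On this ball the maps $\Xi_{\varepsilon_n,k_n}$ are continuous, and they converge uniformly to $\Xi_{0,k^*}$. So they have zeros for large $n$.

Each zero gives a solution of (2.2), (2.3) with $\Lambda>0$ and with the required bolts or nuts at the two ends. By §2.1, this is an adapted Einstein metric on $M$, a contradiction. ∎

**Remark 5.2.** Along such a sequence, the estimates of §4 show that $T$, $\gamma$ and all the $b_j$ are bounded above. Since $c=\varepsilon\gamma$, the volume is $O(\varepsilon)$, while $\Lambda$ is fixed.

The curvature stays bounded on the level $H=0$. In the caps, the sectional curvature $-c''/c$ is of order $\varepsilon^{-2}$ at some point. So for large twist the metrics are not locally homogeneous.

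## 6. The obstruction: proof of Theorem 1.2(1)

Suppose that $m=m'=1$, that $2|q_j|\ge p_j$ for all $j$, and that an adapted Einstein metric exists. Integrating $(cWL_0)'=cW(r_0-\Lambda)$ gives
$$\Lambda\int_0^TcW\,dt=W(0)+W(T)+\int_0^TcWr_0\,dt .$$
Hence $\Lambda>0$.

We work in the variable $s\in[0,s_1]$. The functions $b_j$ and $\Theta$ are smooth up to the ends. So $a_j$ and $\ell_j$ are bounded. Also $\Theta(0)=\Theta(s_1)=0$ and $\Theta_s(0)=\Psi(0)=2$. Define
$$\phi=\frac{\Lambda}{\Theta W}\int_0^sW\,ds,\qquad\lambda_j=\ell_j+\phi,\qquad U=\Psi-2+2\Theta\phi .$$
Then $\phi(0)=\Lambda/2$ and $U(0)=0$, while $\phi\to+\infty$ as $s\to s_1$.

We use (2.6) together with the identities $(a_j)_s=-2a_j\ell_j$ and $(\Theta\phi)_s=\Lambda-\Theta\phi\sum d_j\ell_j$. They give
$$U_s=\Theta\sum_jd_j\big(a_j^2-\lambda_j^2+\phi^2\big), \tag{6.1}$$
$$\big(\Theta W(a_j-\lambda_j)\big)_s=2a_j\,\Theta W(a_j-\lambda_j)+W\Big(a_jU+\frac{2|q_j|-p_j}{b_j^2}\Big), \tag{6.2}$$
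$$\big(\Theta W(a_j+\lambda_j)\big)_s=-2a_j\,\Theta W(a_j+\lambda_j)+W\Big(a_jU+\frac{2|q_j|+p_j}{b_j^2}\Big). \tag{6.3}$$

At $s=0$, equation (2.6) gives $\lambda_j=p_j/(2b_j^2)\in(0,a_j]$. By (6.1), $U>0$ for small $s>0$.

Suppose that $U>0$ on $(0,s_0)$, with $s_0<s_1$. On this interval, (6.2) and (6.3) are linear equations with positive source terms and zero initial values. Hence $|\lambda_j|<a_j$ there. By (6.1), $U$ is increasing on $(0,s_0)$, so $U(s_0)>0$.

It follows that $U>0$ and $\lambda_j<a_j$ on all of $(0,s_1)$. But then $\phi<a_j-\ell_j$ is bounded above, a contradiction. ∎

## 7. Proof of the corollaries

**Proof of Corollary 1.3.** For $n=3$, take $\mathbb P(\mathcal O\oplus\mathcal O(1,q))$ over $\mathbb{CP}^1\times\mathbb{CP}^1$. The first twist is smaller than the index $2$. So Theorem 1.2 applies for all large $q$.

The cohomology ring is $\mathbb Z[a,b,h]/(a^2,\,b^2,\,h^2-h(a+qb))$. Its cubic form is
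$$(xa+yb+zh)^3=z\,(6xy+3qxz+3yz+2qz^2).$$
The Gram matrix of the quadratic factor has determinant $-9q/2$. So for $q\ne0$ this factor is irreducible. The primitive linear factor and the quadratic factor are then determined up to sign. Hence $|q|$ is a homotopy invariant.

For $n\ge4$, put $m=n-2$ and take $\mathbb P(\mathcal O^{\oplus m}\oplus\mathcal O(q))$ over $\mathbb{CP}^2$. Theorem 1.1 applies for all large $q$. The cohomology ring is $\mathbb Z[a,h]/(a^3,\,h^m(h+qa))$. For $q\ne0$, the classes $\pm a$ are the only primitive classes of degree two with vanishing cube.

Any class $h'$ completing $a$ to a basis of $H^2$ has the form $\pm h+ka$. It satisfies a unique relation
$$h'^{\,m+1}+c_1h'^{\,m}a+c_2h'^{\,m-1}a^2=0 .$$
The integer $mc_1^2-2(m+1)c_2$ does not depend on the choices, and it equals $mq^2$. So $|q|$ is again a homotopy invariant.

All these manifolds are toric. The metrics have cohomogeneity one for large $q$, by Remark 5.2. ∎

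**Proof of Corollary 1.4.** Complex vector bundles over $S^2$ are classified smoothly by rank and degree. Tensoring with a line bundle does not change the projectivization. So if $E\to\mathbb{CP}^1$ has rank $m+1\ge3$, then $\mathbb P(E)$ is diffeomorphic to $\mathbb P(\mathcal O^{\oplus m}\oplus\mathcal O(q))$ for every $q\equiv\deg E\pmod{m+1}$.

Theorem 1.1 gives Einstein metrics on these manifolds for large $q$. By Remark 5.2, along a subsequence they have the same Einstein constant and volumes tending to zero. Hence infinitely many of them are pairwise non homothetic. This proves (1).

For (2), apply Case A with the large factor $\mathbb{CP}^1$ and with the sphere factor $Q$ of twist zero. The Kähler structure of an untwisted factor plays no role in §§2.2–5. We obtain Einstein metrics on $\mathbb P(\mathcal O\oplus\mathcal O(q))\times Q$ for all large $q$. This manifold is diffeomorphic to $S^2\times S^2\times Q$ for even $q$, and to $(\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2)\times Q$ for odd $q$. The volume argument applies as before. ∎
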